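\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\om}{\langle\omega\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Suppression of singularities by a magnetic field]{Suppression of singularities in a confined conducting fluid by a strong magnetic field}
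\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A strong magnetic field is expected to calm the motion of a conducting fluid. In the whole space this has been proved: disturbances split into Alfv\'en waves that separate before they can interact. In a closed container the waves cannot separate. One may ask whether the field can still prevent singularities in a large three dimensional flow.

We consider viscous, resistive, incompressible magnetohydrodynamics in an arbitrary smooth, uniformly convex container with a no-slip, insulating wall. No symmetry is assumed, and the viscosity and resistivity are arbitrary positive constants. Let the initial velocity be any smooth divergence free field supported in the container, and let the initial magnetic field be the uniform applied one. We prove that the solution is globally regular once the applied field is strong enough, and that its energy is then dissipated in an arbitrarily short time.

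The proof rests on an approximate wave equation along the field lines, whose error is controlled by the total dissipation. Energy can stay on a field line only at the resonant frequencies of that line, and damping at the wall limits the energy carried by any narrow band of frequencies.
\end{abstract}
\maketitle

\section{Introduction}

Magnetic fields are routinely used to quiet the flow of liquid metals. A classical problem of the subject, studied by Moffatt \cite{Mo} in linear approximation, is to start from an arbitrary motion of the fluid, impose a strong uniform field, and describe how the motion is suppressed.

Let the fluid fill a bounded domain $D\subset\R^3$ surrounded by an insulator. Write the magnetic field as $Ae+b$, where $e=(0,0,1)$ and $A$ is the strength of the applied field. With $J=\curl b$, the equations of magnetohydrodynamics (MHD) are
\begin{equation}\label{mhd}
\begin{aligned}
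&\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=J\times(Ae+b),\quad \dv u=0&&\text{in }D,\\
&\partial_tb+\curl\mathsf E=0,\quad \dv b=0&&\text{in }\R^3,\\
&\mathsf E=\eta J-u\times(Ae+b)\ \text{ in }D,\qquad u=0\ \text{ on }\partial D,\qquad J=0&&\text{in }\R^3\setminus\overline D.
\end{aligned}
\end{equation}
The viscosity $\nu$ and the resistivity $\eta$ are fixed positive numbers. The general existence theory for MHD resembles that of the Navier--Stokes equations, with global weak solutions and local strong ones; see \cite{LS,ST}. For $A=0$ and $b=0$, the system \eqref{mhd} is the Navier--Stokes system.

Bardos, Sulem and Sulem \cite{BSS} proved that in the whole space a strong field gives global regularity for ideal MHD with localized data. Their theorem was extended to dissipative fluids by He, Xu and Yu \cite{HXY}, Cai and Lei \cite{CL}, and Wei and Zhang \cite{WZ}. All these proofs use field lines of infinite length, along which the two families of Alfv\'en waves move apart. Fast rotation has a similar effect, proved through dispersion in the whole space and through Fourier analysis of resonances on tori \cite{BMN,CDGG}.

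These tools are not available in a container of general shape, and three further difficulties appear. Field lines of different lengths oscillate at different frequencies, which drives energy to small scales (phase mixing \cite{HP}). Hartmann layers of thickness $1/A$ form at the wall, so the usual Sobolev estimates are not uniform in $A$. Finally, the layers degenerate along the curve where the field is tangent to the wall \cite{Ro}. We call this curve the \emph{rim}. We know of no earlier global regularity theorem for \eqref{mhd} with large data in a container without symmetry.

Let $\cD$ be the space of divergence free fields in $C^\infty(\R^3)$ that vanish outside $\overline D$.

\begin{thm}\label{main}
Let $D$ be a smooth bounded convex domain whose boundary has positive Gauss curvature, and let $\nu,\eta>0$. Let $u_0\in\cD$, and let $b_0=0$ or, more generally, $b_0=\partial_3\xi_0$ with $\xi_0\in\cD$. Then there is $A_0$ such that for every $A\ge A_0$ the system \eqref{mhd} has a unique global strong solution with data $(u_0,b_0)$. Moreover,
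\begin{equation}\label{decay}
\|u(t)\|_{L^2(D)}^2+\|b(t)\|^2_{L^2(\R^3)}\le \frac{C}{A^{c_0}\,t}\qquad\text{for all }t>0,
\end{equation}
where $c_0>0$ is an absolute constant and $C$ does not depend on $A$.
\end{thm}

\begin{remark}
1. There is no restriction on the size of the data or on the orientation of the container. The threshold $A_0$ depends only on $D,\nu,\eta$ and a Sobolev norm of $(u_0,\xi_0)$ of fixed order.\\
2. Write $x=(y,z)\in\R^2\times\R$. The proof works for every container of the form
\begin{equation}\label{shape}
D=\{q>0\},\qquad q(y,z)=\Lambda(y)-(z-\zeta(y))^2,
\end{equation}
where $\Lambda,\zeta$ are smooth, $\{\Lambda\ge0\}$ is diffeomorphic to a closed disc, and $\nabla\Lambda\ne0$ where $\Lambda=0$. Such containers need not be convex. The appendix shows that the domains of Theorem~\ref{main} have this form.\\
3. Two restrictions on the data remain: they vanish to high order at the wall, and $b_0$ has zero integral along each vertical line. Section~\ref{disc} explains where they are used.
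\end{remark}

The applied field contributes an antisymmetric term to the equations. Such terms can speed up dissipation \cite{CKRZ}, and this effect was used in \cite{KX} to rule out blow up in chemotaxis. Here fast dissipation has to be supplemented by a bound on concentration. The waves are nearly constant along field lines, which makes the nonlinearity critical, as in two dimensions. For large data we must also show that little energy sits near any one field line. A vertical chord of length $L$ can hold energy only at frequencies close to $n\pi A/L$, $n\in\mathbb Z$. On the other hand, friction at the wall forces the frequency distribution of the energy to have a bounded density. Together these facts make the nonlinear terms smaller by a power of $A$.

Several of our tools have a history. Damping of fast waves by boundary layers was exploited in \cite{DGLM}. Proposition~\ref{linear} is a smoothing estimate in the sense of Kato \cite{Ka1}, and we cut off test functions at the wall as in \cite{Ka2}. Anisotropic critical norms appear in \cite{If}, tangential regularity in boundary layer problems in \cite{MR}, and high order approximate solutions in \cite{Gr}. Lemma~\ref{balls} is an elementary relative of the Fefferman--Phong inequality \cite{Fe}.

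Section~\ref{crit} reduces the theorem to the construction of an approximate solution that is small in a multiplier norm. In Section~\ref{wave} we derive the wave equation on the chords and estimate the linear solution. Section~\ref{tang} treats derivatives tangent to the wall, and Section~\ref{conc} contains the concentration estimates. The proof is completed in Section~\ref{proof}. Section~\ref{disc} discusses what remains open, and three auxiliary facts are proved in the appendix.

We use the notation
\[
R=A^{\varepsilon},\qquad h=R^{-3},\qquad c_0=1/40000,
\]
where $\varepsilon\le10^{-4}$ is a positive absolute constant fixed in Section~\ref{proof}, and $A$ is always large. Constants hidden in $\lesssim$ may depend on $D,\nu,\eta,\varepsilon$, the data and the number of derivatives taken, but not on $A$. In an expression $R^C$, the exponent $C$ is absolute and independent of $\varepsilon$. Powers of $\log A$ are absorbed into $R^C$.

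\section{Global existence: the multiplier criterion}\label{crit}

We extend velocities by zero outside $D$. Let $\widetilde\cV$ be the space of pairs $U=(u,b)$ such that $u\in H_0^1(D)$, $\dv u=0$, $b\in H^1(\R^3)$ and $\curl b=0$ outside $D$. Let $\cV$ be its subspace defined by $\dv b=0$. Fields may be complex and all pairings are bilinear. The symbol $\|\cdot\|$ denotes the spatial $L^2$ norm. We write
\[
Z=(\Omega,J)=(\curl u,\curl b).
\]
Since $Z$ is supported in $\overline D$, the Biot--Savart law gives
\begin{equation}\label{poinc}
\|U\|\lesssim\|Z\|_{H^{-1}(\R^3)}\lesssim\|Z\|=\|\nabla U\|\qquad (U\in\cV).
\end{equation}
For $Y=(v,c)\in\widetilde\cV$, a vector field $w$, and $F=(F^1,F^2)\in L^2(D)$, put
\begin{gather*}
a(U,Y)=\nu\int_D\nabla u:\nabla v+\eta\int_{\R^3}\nabla b:\nabla c,\qquad
\langle F,Y\rangle=\int_DF^1:\nabla v+F^2\cdot\curl c,\\
\ell_w(U,Y)=\int_D\curl b\cdot(v\times w)-\curl c\cdot(u\times w),\qquad \ell=\ell_e .
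\end{gather*}
The form $\ell$ is antisymmetric. With $Q(U,Y)=(u\otimes v-b\otimes c,\ u\times c)$, the weak form of \eqref{mhd} is
\begin{equation}\label{weak}
(\partial_tU,Y)+a(U,Y)+A\ell(U,Y)=\langle Q(U,U),Y\rangle\qquad\text{for all }Y\in\cV .
\end{equation}
A \emph{global strong solution} is a solution of \eqref{weak} with $U\in L^\infty(0,\infty;\cV)$ and $\partial_tU\in L^\infty(0,\infty;L^2)\cap L^2(0,\infty;\cV)$.

We will work on the whole time axis with the linear equation
\begin{equation}\label{lin}
(\partial_tU,Y)+a(U,Y)+A\ell(U,Y)=\langle F,Y\rangle+(f,Y).
\end{equation}
Here $F,f$ are square integrable in space and time, and $f$ is a pair of divergence free fields on $\R^3$ supported in $\overline D$. Adding a gradient to $c$ changes no term of \eqref{lin}, so all test functions $Y\in\widetilde\cV$ are allowed. By the Fourier transform in time and the Lax--Milgram lemma, \eqref{lin} has a unique solution in $L^2(\R;\cV)$. We denote it by $\cK F+\cK f$. The energy identity gives, uniformly in $A$,
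\begin{equation}\label{energy}
\|U\|_E:=\sup_t\|U(t)\|+\|U\|_{L^2_tH^1(\R^3)}\lesssim\|F\|_{L^2_{t,x}}+\|f\|_{L^2_{t,x}}.
\end{equation}
The same bound holds on every half line $(-\infty,T)$.

The time frequency will be written as $\sigma=A\omega$, and $\om=1+|\omega|$. We call a function \emph{band limited} if its time spectrum lies in $|\omega|\lesssim R$. By Bernstein's inequalities, a time derivative of such a function costs a factor $AR$, and passing from $L^2_t$ to $L_t^\infty$ costs $(AR)^{1/2}$. Let $\Pi$ be the multiplier $\chi(\omega/R)$, where $\chi\in C_c^\infty(-2,2)$ is even, $0\le\chi\le1$, and $\chi=1$ on $[-1,1]$.

Next we continue the linear solution smoothly to negative times. On $\cD\times\partial_3\cD$ the generator of \eqref{lin} is the differential operator
\[
\mathsf M(u,b)=(\nu\Delta u+A\partial_3b,\ \eta\Delta b+A\partial_3u),
\]
which preserves this space. Let $U_0=(u_0,b_0)$, fix an integer $k_0\ge10+1/\varepsilon$, and define
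\[
V^0(t)=\chi(At)\sum_{k=0}^{k_0}\frac{t^k}{k!}\mathsf M^kU_0,\qquad
f_0=\mathbf 1_{t<0}\,(\partial_t-\mathsf M)V^0,\qquad V=\cK f_0 .
\]
Then $V=V^0$ for $t\le0$, and for $t\ge0$ the field $V$ is the linear solution with data $U_0$. The operator $\mathsf M/A$ has bounded coefficients, and $f_0$ vanishes to order $k_0$ at $t=0$. Therefore $\widehat f_0(\sigma)=(g,\partial_3\xi)$ with $g,\xi\in\cD$ and
\begin{equation}\label{source}
\|g\|_{H^s}+\|\xi\|_{H^s}\lesssim\om^{-k_0}\qquad\text{for every }s.
\end{equation}

The strength of the nonlinearity will be measured by the multiplier norm
\[
\|U\|_{\cM}=\sup\big\{\|\varphi U\|_{L^2(\R\times D)}:\ \|\varphi\|_E\le1\big\}.
\]
It is invariant under time translations, and
\begin{equation}\label{bilin}
\|Q(U,Y)\|_{L^2_{t,x}}+\|Q(Y,U)\|_{L^2_{t,x}}\lesssim\|U\|_\cM\|Y\|_E,\qquad \|U\|_\cM\lesssim\|U\|_{L^4_tH^1}.
\end{equation}
The last bound follows from $E\subset L^4_tL^3_x$.

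\begin{prop}\label{criterion}
Suppose that for large $A$ there are real band limited fields $U^a\in L^2(\R;\cV)$ with
\[
\|U^a\|_\cM\to0\ \text{ as }A\to\infty,\qquad \|\Pi V+\cK Q(U^a,U^a)-U^a\|_E\lesssim A^{-1/2}.
\]
Then for large $A$ there is a unique global strong solution $U$ with data $U_0$, and $\|U-U^a\|_E\lesssim A^{-1/2}$ on $(0,\infty)$.
\end{prop}

\begin{proof}
Put $F_0=\mathbf 1_{t<0}\,Q(V^0,V^0)$. We solve $U=V+\cK Q(U,U)-\cK F_0$ in the form $U=U^a+W$. The equation for $W$ is
\begin{equation}\label{fix}
W=W_0+\cK\big[Q(U^a,W)+Q(W,U^a)+Q(W,W)\big],
\end{equation}
where $W_0=(V-\Pi V)+(\Pi V+\cK Q(U^a,U^a)-U^a)-\cK F_0$. Let $\delta_\tau W=W(\cdot+\tau)-W$ and
\[
\|W\|_{E'}=\|W\|_E+\sup_{\tau\neq0}\,(AR|\tau|)^{-1/3}\|\delta_\tau W\|_E .
\]
The part of $W$ with time frequency of order $2^kAR$ has $L^2_tH^1$ norm $\lesssim2^{-k/3}\|W\|_{E'}$. By Bernstein's inequality and summation over $k\ge0$,
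\begin{equation}\label{serrin}
\|W\|_\cM\lesssim\|W\|_{L^4_tH^1}\lesssim(AR)^{1/4}\|W\|_{E'} .
\end{equation}

We claim that $\|W_0\|_{E'}\lesssim A^{-1/2}$. For the first term of $W_0$ this follows from \eqref{energy}, \eqref{source} and the choice of $k_0$. The second term is band limited, so its $E'$ and $E$ norms are comparable. For the third, note that $F_0$ is bounded, lives on a time interval of length $2/A$, and has time derivative $O(A)$ apart from one jump. Hence $\|F_0\|_{L^2_{t,x}}\lesssim A^{-1/2}$ and $\|\delta_\tau F_0\|_{L^2_{t,x}}\lesssim\min(A^{-1},|\tau|)^{1/2}$.

Since $U^a$ is band limited, $\|\delta_\tau U^a\|_\cM\lesssim\min(1,AR|\tau|)\|U^a\|_\cM$. By \eqref{energy}, \eqref{bilin} and \eqref{serrin}, the linear part of \eqref{fix} has norm $\lesssim\|U^a\|_\cM$ on $E'$, and the bilinear part has norm $\lesssim(AR)^{1/4}$. The contraction principle gives a solution with $\|W\|_{E'}\lesssim A^{-1/2}$. In particular $U\in L^4_tH^1$ and $\|U\|_\cM\to0$.

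On $(-\infty,0)$ we have $U-V^0=\cK[Q(U,U)-Q(V^0,V^0)]$. Also $\|V^0\|_\cM\le\|V^0\|_{L^2_tL^\infty_x}\lesssim A^{-1/2}$. So \eqref{energy} and \eqref{bilin} force $U=V^0$ for $t\le0$. Thus $U(0)=U_0$, and $U$ solves \eqref{weak} for $t>0$.

The remaining bounds may depend on $A$. The difference $Y$ of two solutions $U,\widetilde U\in L^4_tH^1$ satisfies
\[
\frac d{dt}\|Y\|^2+a(Y,Y)\lesssim\big(\|\nabla U\|^4+\|\nabla\widetilde U\|^4\big)\|Y\|^2 .
\]
This gives uniqueness. The constant field $U_0$ solves \eqref{weak} with an additional force in $L^2$, so the same computation gives $\|U(\tau)-U_0\|=O(\tau)$. Taking $Y=\delta_\tau U$ and letting $\tau\to0$, we obtain $\partial_tU\in L^\infty_tL^2\cap L^2_t\cV$. Finally, $a(U,U)=-(\partial_tU,U)$ is bounded.
\end{proof}

To estimate the multiplier norm we use averages over balls,
\[
\mu_r(t)=\sup_{x_0\in D}\ r^{-3}\int_{B_r(x_0)\cap D}|U(t,x)|^2\,dx .
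\]

\begin{lem}\label{balls}
Let $U$ be band limited. Suppose that for each $r\in[A^{-2},1]$ we have $\mu_r(t)\le\alpha^2r^{-2}+g_r(t)$, where $g_r\geq 0$ and $\int g_r\,dt\le\alpha^2$. Then $\|U\|_\cM\lesssim R\,(\alpha+A^{-1/2}\|U\|_E)$.
\end{lem}

The proof is in the appendix.

\section{The wave equation on the chords}\label{wave}

Several of our estimates concern fields $U,U'\in\cV$ that satisfy
\begin{equation}\label{stat}
A(U',Y)+a(U,Y)+A\ell(U,Y)=\langle F,Y\rangle+(f,Y)\qquad\text{for all }Y\in\widetilde\cV .
\end{equation}
This covers a band limited solution of \eqref{lin} at a fixed time, with $U'=A^{-1}\partial_tU$. It also covers the Fourier transform of a solution at a fixed frequency, with $U'=i\omega U$. Let $Z'=(\Omega',J')$ be the curl of $U'=(u',b')$, and set
\begin{gather*}
G=\|\nabla U\|+\|\nabla U'\|+\|F\|+A^{-1/2}\|f\|,\\
|\Phi|_A=A^{-1/2}\|\Phi\|_{H^2(D)}+\|\Phi\|_{H^1(D)}+\|\nabla\Phi\|_{L^2(\partial D)} .
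\end{gather*}

\begin{lem}\label{wall}
If \eqref{stat} holds, then
\begin{align}
\Big|\int_D\Omega'\cdot\Phi+J\cdot\partial_3\Phi\Big|&\lesssim A^{-1/2}G\,|\Phi|_A\quad\text{for }\Phi\in H^2(D)\cap H^1_0(D),\label{wa}\\
\Big|\int_DJ'\cdot\Phi+\Omega\cdot\partial_3\Phi\Big|&\lesssim A^{-1/2}G\,|\Phi|_A\quad\text{for all }\Phi\in H^2(D).\label{wb}
\end{align}
\end{lem}

There is no boundary condition on $\Phi$ in \eqref{wb}. So the lemma says that on each vertical chord the vorticity solves the wave equation with Dirichlet conditions, in a weak and approximate sense.

\begin{proof}
Let $\vartheta=\chi(2A\dist(x,\partial D))$. It is supported in the collar $D_A=\{x\in D:\dist(x,\partial D)<1/A\}$. Integration along normals gives
\begin{equation}\label{collar}
\|g\|_{L^2(D_A)}\lesssim A^{-1/2}\|g\|_{L^2(\partial D)}+A^{-1}\|\nabla g\|_{L^2(D_A)} .
\end{equation}

Let $\Phi\in H^2\cap H_0^1$. Applying \eqref{collar} to $\Phi$ and $\nabla\Phi$, we get
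\[
A^{1/2}\|\nabla(\vartheta\Phi)\|+A^{-1/2}\|\nabla^2(\vartheta\Phi)\|\lesssim|\Phi|_A .
\]
Test \eqref{stat} with $Y=(\curl((1-\vartheta)\Phi),0)$ and divide by $A$. The result is
\[
\Big|\int_D(u'-J\times e)\cdot\curl\Phi\Big|\lesssim A^{-1/2}G|\Phi|_A .
\]
Since $e\times\curl\Phi=\nabla\Phi_3-\partial_3\Phi$ and $\dv J=0$, this is \eqref{wa}.

Now let $c\in H^1(D)$ be arbitrary. Test \eqref{stat} with $Y=(0,(1-\vartheta)c)$, extended by zero. Using $\curl(u\times e)=\partial_3u$ and \eqref{collar}, we find
\begin{equation}\label{relaxed}
\Big|\int_D(b'-\partial_3u)\cdot c\Big|\lesssim A^{-1/2}G\Big(A^{-1/2}\|c\|_{H^1(D)}+\|c\|_{L^2(D)}+\|c\|_{L^2(\partial D)}\Big).
\end{equation}
Given $\Phi\in H^2(D)$, let $\psi$ be the decaying harmonic function outside $D$ with $\partial_n\psi=n\cdot\curl\Phi$, where $n$ is the outer normal of $D$. Continue $\psi$ into $D$ as the harmonic function with the same trace, and take $c=\curl\Phi-\nabla\psi$. The Neumann-to-Dirichlet map gains one derivative, so
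\[
\|\psi\|_{H^1(\partial D)}\lesssim\|\nabla\Phi\|_{L^2(\partial D)},\qquad\|\psi\|_{H^{3/2}(\partial D)}\lesssim\|\Phi\|_{H^2(D)} .
\]
By the standard estimates for the Dirichlet problem, the bracket in \eqref{relaxed} is then $\lesssim|\Phi|_A$.

It remains to identify the left side of \eqref{relaxed}. Since $u\in H^1_0$ is divergence free, $-\int\partial_3u\cdot c=\int\Omega\cdot\partial_3\Phi$. The wall is a topological sphere, so $b'=\nabla\Psi$ outside $D$. Extend $\Psi$ into $D$ as an $H^2_{\rm loc}$ function. Since $b'$ is orthogonal to $\nabla\psi$ in $L^2(\R^3)$,
\[
\int_Db'\cdot\nabla\psi=-\int_{\R^3\setminus D}\nabla\Psi\cdot\nabla\psi=\int_{\partial D}\Psi\,n\cdot\curl\Phi=\int_D\nabla\Psi\cdot\curl\Phi .
\]
The field $b'-\nabla\Psi$ vanishes on $\partial D$. Hence $\int_Db'\cdot c=\int_D(b'-\nabla\Psi)\cdot\curl\Phi=\int_DJ'\cdot\Phi$, which proves \eqref{wb}.
\end{proof}

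As a first application, we show that the linear solution is short lived and is spread over many frequencies.

\begin{prop}\label{linear}
We have $\|V\|_{L^2_{t,x}}^2\lesssim A^{-1/6}$. Let $V_\Sigma$ be obtained from $V$ by a time multiplier that is bounded by $1$ and supported in a set $\Sigma$ of values of $\omega$. Let $G_\Sigma(t)$ be the quantity $G$ for this solution. Then
\begin{equation}\label{band}
\|V_\Sigma\|_E^2+\|G_\Sigma\|_{L^2_t}^2\lesssim\min(1,|\Sigma|).
\end{equation}
\end{prop}

\begin{proof}
Fix $\omega$. Let $U=\widehat V(\sigma)$ and $G_0=\|\nabla U\|+A^{-1/2}\|\widehat f_0\|$, so that $G\le\om G_0$.

Take $\gamma\in H^5(\R^3)$ supported in a fixed ball containing $\overline D$. Solve $(\partial_3^2+\omega^2)\Phi^0=\gamma$ with $\Phi^0=0$ below this ball. Then $\|\Phi^0\|_{H^5(D)}\lesssim\|\gamma\|_{H^5}$ uniformly in $\omega$. Choose a harmonic function $p$ in $D$ so that $v=\curl\Phi^0-\nabla p$ is tangent to the wall. By Lemma~\ref{potential}, $v=\curl\Phi$ with $\Phi\in H^1_0$ and $\|\Phi\|_{H^3}\lesssim\|\gamma\|_{H^5}$. Since $u$ is orthogonal to gradients,
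\[
\int\Omega\cdot\gamma=\int u\cdot(\partial_3^2+\omega^2)v=\int\Omega\cdot(\partial_3^2+\omega^2)\Phi .
\]
The last integral is the sum of the integral in \eqref{wa} for $-i\omega\Phi$ and the integral in \eqref{wb} for $\partial_3\Phi$. This bounds $\Omega$ in $H^{-5}(\R^3)$, and another use of \eqref{wb} bounds $\omega J$:
\begin{equation}\label{obs}
\|\Omega\|_{H^{-5}}+|\omega|\,\|J\|_{H^{-6}}\lesssim\om^2A^{-1/2}G_0 .
\end{equation}

Testing the equation with $(\xi,0)$, $\xi\in\cD$, gives
\[
\int b\cdot\partial_3\xi=-i\omega\int u\cdot\xi+O\big(A^{-1/2}G_0\|\xi\|_{H^1}\big).
\]
Introduce the Hilbert seminorm
\[
\|U\|_*=\sup\Big\{\Big|\int u\cdot g+b\cdot\partial_3\xi\Big|:\ g,\xi\in\cD,\ \|g\|_{H^5}^2+\|\xi\|_{H^5}^2\le1\Big\}.
\]
Writing $g$ and $\xi$ as curls and using \eqref{obs}, we get $\|U\|_*\lesssim\om^3A^{-1/2}G_0$. The energy identity and \eqref{source} give $\|\nabla U\|^2\lesssim\om^{-k_0}\|U\|_*$. It follows that
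\begin{equation}\label{density}
G_0\lesssim A^{-1/2}\om^{3-k_0},\qquad\|U\|_*\lesssim A^{-1}\om^{6-k_0}.
\end{equation}

By \eqref{poinc}, \eqref{obs} and interpolation between $L^2$ and $H^{-6}$,
\[
\|U\|\lesssim A^{-1/12}\om^{1/3}(1+|\omega|^{-1/6})\,G_0 .
\]
We square and integrate in $d\sigma=A\,d\omega$ to obtain the first claim. The bound for $G_\Sigma$ follows from \eqref{density} in the same way. Finally, let $(g_\Sigma,\partial_3\xi_\Sigma)$ be the source of $V_\Sigma$. By the energy identity, Plancherel's theorem, \eqref{source} and \eqref{density},
\[
\|V_\Sigma\|_E^2\lesssim\|(g_\Sigma,\xi_\Sigma)\|_{L^2_tH^5}\Big(\int\|V_\Sigma(t)\|_*^2\,dt\Big)^{1/2}\lesssim\int_\Sigma\om^{-8}\,d\omega .\qedhere
\]
\end{proof}

\section{Regularity along the wall}\label{tang}

Let $X$ be a smooth vector field, supported in a fixed ball and tangent to $\partial D$. Suppose that $|\nabla^kX|\lesssim\beta^k$ for all $k\ge0$, where $\beta\ge1$, and put $B=\beta^3$. We also write $X$ for the operator $X\cdot\nabla$ acting on components.

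The flow $\phi_s$ of $X$ acts on $\widetilde\cV$ by
\[
T_s(u,b)=\big((\det D\phi_s)(D\phi_s)^{-1}u\circ\phi_s,\ (D\phi_s)^{T}b\circ\phi_s\big).
\]
Thus $u$ and $\curl b$ are pulled back as $2$-forms, and $b$ as a $1$-form. Let $U_j=\partial_s^jT_sU|_{s=0}$. Since the generator of $T_s$ is $X$ plus a matrix built from $\nabla X$,
\begin{equation}\label{convert}
\|X^jU\|_{L^2(D)}+\|X^j\nabla U\|_{L^2(D)}\lesssim\sum_{i\le j}B^{j-i}\|\nabla U_i\| .
\end{equation}
In this section $U_0$ means $U$. Let $e_k$ be the $k$-th Lie derivative of the constant field $e$ along $X$. Then $e_1=-\partial_3X$ and $|e_k|+|\nabla e_k|\lesssim B^k$.

\begin{lem}\label{commute}
Let $U$ solve \eqref{stat} with $U'=i\omega U$, $\omega\ne0$. Suppose that $X^i(F,f)\in L^2(D)$ for all $i$. Then $U_j\in\widetilde\cV$, and
\begin{equation}\label{eqj}
i\sigma(U_j,Y)+a(U_j,Y)+A\ell(U_j,Y)=\mathcal R_j(Y)\qquad\text{for all }Y\in\widetilde\cV,
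\end{equation}
where
\begin{align*}
|\mathcal R_j(Y)|\lesssim{}&\sum_{i\le j}B^{j-i}\|X^i(F,f)\|\,\|\nabla Y\|
+\sum_{i<j}B^{j-i}\big(|\sigma|\|U_i\|\|Y\|+\|\nabla U_i\|\|\nabla Y\|\big)\\
&+A\sum_{i<j}\|U_i\|\big(\|e_{j-i}\|_{L^\infty(D)}\|\nabla Y\|+\|\nabla e_{j-i}\|_{L^\infty(D)}\|Y\|\big).
\end{align*}
\end{lem}

\begin{proof}
Let $\mathcal B$ be the form on the left of \eqref{eqj}. The real part of $\mathcal B(Y,\overline Y)$ controls $\|\nabla Y\|^2$, and the imaginary part then controls $\|Y\|^2$. So $\mathcal B$ is an isomorphism from $\widetilde\cV$ to its dual.

Put $\mathcal B_s(\cdot,\cdot)=\mathcal B(T_{-s}\cdot,T_{-s}\cdot)$. Then
\[
\mathcal B_s(T_sU,Y)=\langle F,T_{-s}Y\rangle+(f,T_{-s}Y).
\]
After the change of variables $x\mapsto\phi_s(x)$, the coefficients on both sides are smooth functions of $D\phi_s$, at most quadratic in $D^2\phi_s$, and the sources are composed with $\phi_s$. Hence $s\mapsto T_sU$ is smooth near $0$ with values in $\widetilde\cV$, and we may differentiate $j$ times. The $k$-th derivative of a coefficient at $s=0$ is $O(\beta^{k+2})=O(B^k)$ for $k\ge1$. This gives the first line of the bound.

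The form $\ell_w(U,Y)$ is invariant when $U$, $Y$ and the vector field $w$ are pulled back together. So the $k$-th derivative of the coupling term is $A\ell_{e_k}$. Integrating by parts in $\int\curl b\cdot(v\times e_k)$ gives the second line.
\end{proof}

We apply the lemma to two vector fields. The first slides the short chords along the rim:
\begin{equation}\label{rimfield}
X_{\rm r}=\chi(\Lambda/h)\,\big(\nabla^\perp\Lambda,\ \nabla^\perp\Lambda\cdot\nabla\zeta\big),
\end{equation}
cut off away from $\overline D$. On $D$ this field is divergence free, does not depend on $z$, and annihilates $q$. Here $\beta=1/h$ and $B=R^9$.

\begin{definition}
A family of band limited fields $F$, depending on $A$, is \emph{rim regular} if there is $N$ such that $\|X_{\rm r}^jF\|_{L^2(\R\times D)}\lesssim A^NR^{9j}$ for every $j\ge0$.
\end{definition}

The point is that $N$ does not depend on $j$. By \eqref{source}, $\Pi f_0$ is rim regular.

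\begin{lem}\label{rimreg}
If $F$ and $f$ are rim regular and $U=\cK F+\cK f$, then $U$, $\nabla U$ and $Q(U,U)$ are rim regular. Moreover,
\begin{equation}\label{rimone}
\|X_{\rm r}Z\|_{L^2(\R\times D)}\lesssim R^{10}\big(\|Z\|_{L^2_{t,x}}+A^{-1}\big).
\end{equation}
\end{lem}

\begin{proof}
Fix a frequency with $0<|\omega|\lesssim R$, and let $\tn Y^2=|\sigma|\|Y\|^2+\|\nabla Y\|^2$. All $e_k$ with $k\geq1$ vanish on $D$. So $|\mathcal R_j(Y)|\lesssim\varrho\,\tn Y$, where
\[
\varrho=\sum_{i\le j}B^{j-i}\|X_{\rm r}^i(F,f)\|+\sum_{i<j}B^{j-i}\tn{U_i}.
\]
Let $j\ge1$ and $U_j=(u_j,b_j)$. Test \eqref{eqj} with $(\bar u_j,\bar b_j)$ and take the real part. Then test it with $(\bar u_j,-\bar b_j)$, for which $a$ and $\ell$ are real, and take the imaginary part. We obtain
\begin{equation}\label{equi}
\|\nabla U_j\|^2+|\sigma|\,\big|\|u_j\|^2-\|b_j\|^2\big|\lesssim\varrho\,\tn{U_j}.
\end{equation}

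The field $u_j$ is supported on chords of length $O(h^{1/2})$, which are too short to resonate. To use this, take $Y=(0,(z-\zeta)\bar u_j)$. By Poincar\'e's inequality on the chords, $\tn Y\lesssim h^{1/2}\tn{U_j}$. Also
\[
\operatorname{Re}\ell(U_j,Y)=-\operatorname{Re}\int(z-\zeta)\,\partial_3u_j\cdot\bar u_j=\tfrac12\|u_j\|^2 .
\]
So \eqref{eqj} gives $|\sigma|\|u_j\|^2\lesssim|\omega|h^{1/2}\tn{U_j}(\tn{U_j}+\varrho)$. Since $|\omega|h^{1/2}\lesssim R^{-1/2}$ is small, this and \eqref{equi} imply $\tn{U_j}\lesssim\varrho$.

For $j=0$, the energy identity and \eqref{poinc} give $\tn U\lesssim A\|(F,f)\|$. By induction, $\tn{U_j}\lesssim A\sum_{i\le j}B^{j-i}\|X_{\rm r}^i(F,f)\|$. Now \eqref{convert} and Plancherel's theorem show that $U$ and $\nabla U$ are rim regular. For $Q(U,U)$ we use the Leibniz rule, the bound $\|g_1g_2\|_{L^2_{t,x}}\lesssim\|g_1\|_{L^\infty_tH^1(D)}\|g_2\|_{L^2_tH^1(D)}$, and Bernstein's inequality. This only increases $N$.

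Finally, $X_{\rm r}$ is skew-adjoint on $L^2(\R\times D)$. In the norm of this space,
\[
\|X_{\rm r}Z\|\le\|Z\|^{1-1/j}\|X_{\rm r}^jZ\|^{1/j}\lesssim R^9A^{(N+1)/j}\big(\|Z\|+A^{-1}\big).
\]
Choosing $j\ge(N+1)/\varepsilon$ proves \eqref{rimone}.
\end{proof}

The second field lives on long chords. Fix $y_0$ with $\Lambda(y_0)\ge h/2$ and a unit vector $\tau\in\R^2$ orthogonal to $\nabla\Lambda(y_0)$. With $r_0=A^{-1/24}$, let
\begin{equation}\label{locfield}
X_0=\chi\Big(\frac{|y-y_0|}{r_0}\Big)\Big(\tau,\ \tau\cdot\nabla\zeta+(z-\zeta)\frac{\tau\cdot\nabla\Lambda}{2\Lambda}\Big),
\end{equation}
again cut off away from $\overline D$. The function $X_0q$ is a multiple of $q$, so $X_0$ is tangent to the wall. Here $B=r_0^{-3}=A^{1/8}$, and $|e_1|\lesssim r_0/h$ on $D$.

\begin{lem}\label{locreg}
Let $m=A^{1/2-1/60}$. For every $j$ we have $\sup_t\|X_0^j\,\Pi V(t)\|_{L^2(D)}\lesssim A^3m^j$, uniformly in $y_0$.
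\end{lem}

\begin{proof}
Let $U=\widehat V(\sigma)$ with $0<|\omega|\le2R$. We show by induction that
\[
\|U_j\|\lesssim Am^{j-1},\qquad\|\nabla U_j\|\lesssim Am^j .
\]
For $j=0$ both norms are $O(1)$. For $j\geq1$, the first bound follows from $\|U_j\|\lesssim\|\nabla U_{j-1}\|+B\|U_{j-1}\|$ and $B\le m$. For the second, test \eqref{eqj} with $\overline U_j$ and take the real part:
\[
\|\nabla U_j\|^2\lesssim Am^j\|\nabla U_j\|\Big(1+\frac{Ar_0}{hm^2}+\frac{AB^2}{m^3}\Big)+(Am^j)^2\,\frac{ARB}{m^3}.
\]
All three fractions are at most $1$, which closes the induction. Now use \eqref{convert} and integrate over $|\sigma|\le2AR$.
\end{proof}

\section{Concentration estimates}\label{conc}

Fix a length $d$ with $A^{-1/1000}\le d\le h^2$. Write the Biot--Savart law as $U=\Gamma*Z$. Using a smooth dyadic partition of unity, split
\[
U=U^<+U^>,\qquad U^<=\sum_{\rho=d,\,d/2,\,d/4,\dots}\Gamma_\rho*Z ,
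\]
where $\Gamma_\rho$ is supported in $|x|\le2\rho$ and $|\nabla^k\Gamma_\rho|\lesssim\rho^{-2-k}$. Moving the curl onto the kernel gives
\begin{equation}\label{far}
\|U^>\|_{L^\infty}\lesssim d^{-3/2}\|U\|.
\end{equation}
We estimate $U^<$ first on long chords and then near the rim.

Let $\Lambda(y_0)\ge h/2$, and write $\cC_r=\{x\in D:|y-y_0|\le r\}$. Over $\cC_{4d}$, the endpoints $z_\pm=\zeta\pm\sqrt\Lambda$ of the chords have derivatives up to order three bounded by $R^C$. The chord length $L=z_+-z_-$ is at least $h^{1/2}$. Let $\|g\|_{2,p}$ be the $L^2(dy)$ norm of $\|g(y,\cdot)\|_{L^p(dz)}$. Define the Hilbert seminorm
\[
[Z]=\sup\Big\{\Big|\int Z\cdot\varphi\Big|:\ \varphi\in H^2\cap H^1_0(D),\ \varphi=0\text{ off }\cC_{4d},\ \|\varphi\|_{H^1}^2+A^{-1}\|\varphi\|^2_{H^2}\le1\Big\}.
\]
Clearly $[Z]\lesssim\|U\|$.

\begin{lem}\label{long}
If \eqref{stat} holds, then
\[
\|\mathbf 1_{\cC_{2d}}U^<\|_{2,\infty}\lesssim R^C\big([Z]+[Z']+A^{-1/2}G\big).
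\]
\end{lem}

It is important that the constant does not depend on $d$.

\begin{proof}
We argue by duality. Let $g$ be supported in $\cC_{2d}$ with $\|g\|_{2,1}=1$. Then $\int(\Gamma_\rho*Z)\cdot g=\int Z\cdot\varphi$, where $\varphi$ is supported in $|y-y_0|\le4d$. By Young's inequality,
\begin{equation}\label{phi}
\|\nabla^k\varphi\|_{2,1}\lesssim\rho^{1-k},\qquad\|\nabla^k\varphi\|_{2,\infty}\lesssim\rho^{-k},\qquad\|\varphi\|\lesssim\rho^{1/2}.
\end{equation}
By the last bound, the scales $\rho\le1/A$ contribute $O(A^{-1/2}G)$ in total. There are $O(\log A)$ other scales, and we treat each separately.

Split $\varphi$ into two parts, supported in $z-\zeta\ge-h$ and in $z-\zeta\le h$. Since $\rho\le h$, this preserves \eqref{phi}. By symmetry it suffices to consider the first part. Let $\lambda=\min(h,A\rho^2)\ge1/A$, and define on $D$
\[
\Phi(y,z)=-\int_z^{z_+}\varphi(y,s)\,\chi\Big(\frac{s-z}\lambda\Big)ds,\qquad
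\varphi^\flat(y,z)=-\frac1\lambda\int_z^{z_+}\varphi(y,s)\,\chi'\Big(\frac{s-z}\lambda\Big)ds .
\]
Both functions vanish on $\partial D$, and $\varphi=\partial_3\Phi+\varphi^\flat$.

Substitute $s\mapsto z+s$ and differentiate. This produces similar integrals of the derivatives of $\varphi$. It also produces endpoint terms, which are supported in $z_+-z\le2\lambda$ and lose at most one factor $1/\lambda$ at second order. So \eqref{phi} gives
\begin{gather*}
\|\Phi\|\lesssim\rho,\qquad\|\nabla\Phi\|+\|\nabla\Phi\|_{L^2(\partial D)}\lesssim R^C,\qquad\|\varphi^\flat\|\lesssim\lambda^{-1/2}\rho,\\
\|\nabla^2\Phi\|\lesssim R^C\big(\lambda^{1/2}\rho^{-1}+\lambda^{-1/2}\big)\lesssim R^CA^{1/2}.
\end{gather*}
Thus $|\Phi|_A\lesssim R^C$. Let $\Phi^\sharp$ be $\Phi$ with its two vector components exchanged. By Lemma~\ref{wall},
\begin{equation}\label{slide}
\int Z\cdot\varphi=\int Z\cdot\varphi^\flat-\int Z'\cdot\Phi^\sharp+O\big(A^{-1/2}G|\Phi|_A\big).
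\end{equation}
If $\rho\le A^{-1/2}$, then $\|\Phi\|+\|\varphi^\flat\|\lesssim R^CA^{-1/2}$, and both integrals on the right are $O(R^CA^{-1/2}G)$. If $\rho\ge A^{-1/2}$, then $\lambda=h$, so $\varphi^\flat$ obeys the same bounds as $\Phi$ up to a factor $1/h$. The two integrals are then $O(R^C([Z]+[Z']))$.
\end{proof}

Away from the resonant frequencies of the chord, the seminorm $[Z]$ is itself small.

\begin{lem}\label{off}
Suppose that \eqref{stat} holds with $U'=i\omega U$, where $|\omega|\le2R$ and $|\sin\omega L(y_0)|\ge d^{1/2}$. Then $[Z]\lesssim R^Cd^{-3/2}A^{-1/2}G$.
\end{lem}

\begin{proof}
On $\cC_{4d}$ we have $|\omega||L-L(y_0)|\lesssim R^{5/2}d\le R^{-1/2}d^{1/2}$. So $|\sin\omega L|\ge d^{1/2}/2$ there. Let $\varphi=(\varphi_1,\varphi_2)$ be admissible in the definition of $[Z]$. On each chord solve
\[
i\omega\Phi_1+\partial_3\Phi_2=\varphi_1,\qquad\partial_3\Phi_1+i\omega\Phi_2=\varphi_2,\qquad\Phi_1(z_\pm)=0 .
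\]
Explicitly,
\[
\Phi_1\pm\Phi_2=\int_{z_-}^ze^{\mp i\omega(z-s)}(\varphi_2\pm\varphi_1)(y,s)\,ds\pm\kappa(y)e^{\mp i\omega(z-z_-)},
\]
where $2i\kappa\sin\omega L$ is the sum of the two integrals at $z=z_+$. We differentiate at most twice, so at most three powers of $1/\sin\omega L$ occur. The trace of $\nabla\Phi$ involves only chord integrals of $\varphi$ and $\nabla\varphi$. Hence $|\Phi|_A\lesssim R^Cd^{-3/2}$. Adding \eqref{wa} for $\Phi_1$ and \eqref{wb} for $\Phi_2$ bounds $\int Z\cdot\varphi$ as required.
\end{proof}

Near the rim we use the derivative \eqref{rimfield}. Put $\cN=\|Z\|+\|X_{\rm r}Z\|_{L^2(D)}$.

\begin{lem}\label{rim}
Let \eqref{stat} hold, let $x_0=(y_0,z_0)\in D$ with $\Lambda(y_0)\le h/2$, and let $A^{-2}\le r\le d$. Then
\begin{equation}\label{rima}
r^{-3}\int_{B_r(x_0)\cap D}|U^<|^2\lesssim R\,\cN^2 .
\end{equation}
If in addition $r\ge A^{-11/20}$, then
\begin{equation}\label{rimb}
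r^{-3}\int_{B_r(x_0)\cap D}|U^<|^2\lesssim d^{1/20}(\cN+G)^2 .
\end{equation}
\end{lem}

\begin{proof}
Only points of $D$ with $\Lambda\le h$ are involved. There the horizontal part of $X_{\rm r}$ is $\nabla^\perp\Lambda$, which is bounded away from zero. Let $T$ be the part of $D\cap\{\Lambda\le h\}$ inside a vertical cylinder of radius $O(\rho)$. During a fixed short time, each orbit of $X_{\rm r}$ spends time $O(\rho)$ in $T$. The flow preserves volume, so the Sobolev inequality along the orbits yields
\begin{equation}\label{morrey}
\|Z\|_{L^2(T)}\lesssim\rho^{1/2}\cN .
\end{equation}
It follows that $|\Gamma_\rho*Z|\lesssim\cN$ on $B_r(x_0)$. By Young's inequality, for $\rho_*\le r$,
\begin{equation}\label{inner}
r^{-3}\int_{B_r(x_0)}\Big|\sum_{\rho\le\rho_*}\Gamma_\rho*Z\Big|^2\lesssim(\rho_*/r)^2\cN^2 .
\end{equation}
Taking $\rho_*=r$ proves \eqref{rima}.

For \eqref{rimb} take $\rho_*=A^{-3/5}$, so that $(\rho_*/r)^2\le A^{-1/10}\le d^{1/20}$. It remains to show that for $x\in B_r(x_0)\cap D$,
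\begin{equation}\label{gain}
|\Gamma_\rho*Z(x)|\lesssim\rho^{1/40}(\cN+G)\qquad\text{when }A^{-3/5}\le\rho\le d .
\end{equation}
Each component of $\Gamma_\rho*Z(x)$ equals $\rho^{-2}\int Z\cdot\varphi_0$, where $\varphi_0$ is supported in $B_{2\rho}(x)$ and $|\nabla^k\varphi_0|\lesssim\rho^{-k}$. Let $w=\rho^{21/20}$, $l=\rho^{19/20}$, and $\varphi=\mathbf 1_D(1-\chi(q/w))\varphi_0$. In $D$, the support of $\varphi_0-\varphi$ has measure $O(\rho^2w)$. By \eqref{morrey}, this part contributes $O(\rho^{2+1/40}\cN)$ to the integral.

Assume that $z\ge\zeta$ at $x$, the other case being symmetric. Slide $\varphi$ downward by setting
\[
\Phi=-\int_0^l\Big(1-\frac sl\Big)\varphi(\cdot+se)\,ds,\qquad\varphi^\flat=\frac1l\int_0^l\varphi(\cdot+se)\,ds .
\]
Again $\varphi=\partial_3\Phi+\varphi^\flat$. On the support of $\varphi$ we have $\Lambda\ge q\ge w$ and $z-\zeta\ge-O(\rho)$. During the slide, $(z-\zeta)^2$ is either at most its initial value or is $O(l^2)$. Since $l^2\ll w$, the function $\Phi$ has compact support in $D$. Thus \eqref{slide} holds. Directly from the definitions,
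\[
\|\varphi^\flat\|\lesssim\rho^2l^{-1/2}=\rho^{3/2+1/40},\qquad\|\nabla^k\Phi\|\lesssim\rho^2l^{1/2}w^{-k}=\rho^{(99-42k)/40}.
\]
Using \eqref{morrey} for the first term of \eqref{slide}, we obtain
\[
\Big|\int Z\cdot\varphi\Big|\lesssim\rho^{2+1/40}\cN+G\big(\rho^{99/40}+A^{-1/2}\rho^{57/40}+A^{-1}\rho^{15/40}\big).
\]
Since $A^{-1}\le\rho^{5/3}$, this gives \eqref{gain}.
\end{proof}

We can now estimate multiplier norms. For a general source, the bound is uniform up to a power of $R$.

\begin{prop}\label{forced}
If $F$ is rim regular, then $\|\cK F\|_\cM\lesssim R^C(\|F\|_{L^2_{t,x}}+A^{-1})$.
\end{prop}

\begin{proof}
Let $U=\cK F$, $S=\|F\|_{L^2_{t,x}}+A^{-1}$ and $d=h^2$. We verify the hypothesis of Lemma~\ref{balls} with $\alpha\lesssim R^CS$. The balls with $r\ge d$, and the part $U^>$ on any ball, contribute $O(d^{-3}\|U(t)\|^2)$ to $\mu_r$. This has integral $O(R^CS^2)$.

Let $r\le d$. If $\Lambda(y_0)\le h/2$, then \eqref{rima} bounds the average of $|U^<|^2$ by $R\,\cN(t)^2$. By \eqref{rimone}, this also has integral $O(R^CS^2)$. If $\Lambda(y_0)\ge h/2$, then
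\begin{equation}\label{ballcol}
r^{-3}\int_{B_r(x_0)\cap D}|U^<|^2\lesssim r^{-2}\|\mathbf 1_{\cC_{2d}}U^<\|_{2,\infty}^2 .
\end{equation}
By \eqref{energy} and Bernstein's inequalities, $\|U\|+\|U'\|+A^{-1/2}G\lesssim R^CS$ at every time. So Lemma~\ref{long} bounds \eqref{ballcol} by $r^{-2}R^CS^2$.
\end{proof}

For the linear solution we gain a fixed power of $A$. This is the central estimate of the paper.

\begin{prop}\label{small}
We have $\|\Pi V\|_\cM\lesssim R^CA^{-c_0}$.
\end{prop}

\begin{proof}
Let $U=\Pi V$ and $d=A^{-1/1000}$, so that $d^{1/20}=A^{-2c_0}$. We verify the hypothesis of Lemma~\ref{balls} with $\alpha^2\lesssim R^CA^{-2c_0}$. By \eqref{band}, \eqref{rimone} and Bernstein's inequalities,
\begin{equation}\label{basic}
\|\cN+G\|_{L^2_t}+\sup_t\big(\|U\|+\|U'\|+A^{-1/2}(\cN+G)\big)\lesssim R^C .
\end{equation}
The balls with $r\ge d$ and the part $U^>$ contribute $O(d^{-3}\|U(t)\|^2)$. By Proposition~\ref{linear}, this has integral $O(d^{-3}A^{-1/6})$, which is acceptable. From now on $r\le d$.

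\smallskip
\emph{Balls near the rim.} Let $\Lambda(y_0)\le h/2$. If $r\ge A^{-11/20}$, the right side of \eqref{rimb} has integral $O(R^Cd^{1/20})$. If $r\le A^{-11/20}$, the right side of \eqref{rima} is $O(R^CA)=O(R^CA^{-1/10}r^{-2})$.

\smallskip
\emph{Balls on long chords with $r\ge r_1:=A^{-1/2+1/200}$.} Cover $\{\Lambda\ge h/2\}$ by $O(d^{-2})$ discs of radius $d$ centered in this set. Each ball under consideration meets $D$ inside one of the corresponding columns $\cC_{2d}$. Fix one center $y_0$ and let
\[
\Sigma=\{\omega:\ |\omega|\le2R,\ |\sin\omega L(y_0)|\le d^{1/2}\},\qquad |\Sigma|\lesssim R^2d^{1/2}.
\]
Split $U=U_{\rm res}+U_{\rm off}$ into the parts with time frequencies in $\Sigma$ and outside $\Sigma$. Each part solves \eqref{lin} with the corresponding part of the source.

By Lemma~\ref{long}, \eqref{band} and Bernstein's inequalities,
\[
\sup_t\|\mathbf 1_{\cC_{2d}}U_{\rm res}^<\|^2_{2,\infty}\lesssim R^Cd^{1/2}.
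\]
Through \eqref{ballcol}, the resonant part contributes $O(R^Cd^{1/2}r^{-2})$ to $\mu_r$, uniformly in the column.

For the other part we apply Lemma~\ref{long} at each time, then Plancherel's theorem for the seminorm $[\,\cdot\,]$, and then Lemma~\ref{off} and \eqref{band}. This gives
\[
\int\|\mathbf 1_{\cC_{2d}}U_{\rm off}^<\|_{2,\infty}^2\,dt\lesssim R^Cd^{-3}A^{-1}.
\]
Summing \eqref{ballcol} over all columns, we get a contribution to $\mu_r$ with integral
\[
\lesssim R^Cd^{-5}A^{-1}r_1^{-2}=R^CA^{-1/200}.
\]

\smallskip
\emph{Balls on long chords with $r\le r_1$.} Let $x_0=(y_0,z_0)$ be the center, let $\phi_s$ be the flow of the field \eqref{locfield}, and put $m_1=A^{1/2-1/100}$. Consider the tube
\[
T=\bigcup_{0\le s\le1/m_1}\phi_s(B_r(x_0)\cap D)\subset\cC_{2d}.
\]
For these $s$ the maps $\phi_s$ are uniformly bi-Lipschitz, and on the ball they translate $y$ by $s\tau$. So each point of $T$ is covered for a set of $s$ of measure $O(r)$, and each vertical line meets $T$ in a set of measure $O(r)$. By Lemma~\ref{long}, \eqref{far} and \eqref{basic},
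\[
\int_T|U|^2\lesssim R^C\big(r+r^2m_1^{-1}d^{-3}\big)\lesssim R^Cr .
\]
Along each orbit we use the one dimensional inequality
\[
|g(0)|^2\lesssim m_1\int_0^{1/m_1}\big(|g|^2+m_1^{-2j}|g^{(j)}|^2\big)\,ds .
\]
Integrating over the ball and applying Lemma~\ref{locreg}, we find
\[
r^{-1}\int_{B_r(x_0)\cap D}|U|^2\lesssim m_1\int_T|U|^2+m_1A^6(m/m_1)^{2j}\lesssim R^Cm_1r_1=R^CA^{-1/200},
\]
once $j$ is a large enough absolute constant. So these balls contribute $O(R^CA^{-1/200}r^{-2})$, and Lemma~\ref{balls} completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{proof}

The approximate solution is a Picard iterate of fixed high order. Let
\[
U^{(0)}=0,\qquad U^{(n+1)}=\Pi V+\cK Q(U^{(n)},U^{(n)}),\qquad 0\le n\le n_0:=2/c_0 .
\]
The time spectrum of $U^{(n)}$ lies in $|\omega|\le2^nR$. Since $n_0$ is an absolute constant, all these fields are band limited. By Lemma~\ref{rimreg} and induction, all the sources $Q(U^{(n)},U^{(n)})$ are rim regular.

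Let $C_1\ge1$ be an absolute exponent for which Propositions~\ref{forced} and~\ref{small} hold. We now fix
\[
\varepsilon=\min\Big(10^{-4},\ \frac{c_0}{2C_1(n_0+1)}\Big).
\]
The two propositions, together with \eqref{energy}, \eqref{bilin} and \eqref{band}, give
\begin{align*}
\|U^{(n+1)}\|_E&\lesssim1+\|U^{(n)}\|_\cM\|U^{(n)}\|_E,\\
\|U^{(n+1)}\|_\cM&\lesssim R^{C_1}\big(A^{-c_0}+\|U^{(n)}\|_\cM\|U^{(n)}\|_E\big).
\end{align*}
By induction, for $n\le n_0+1$,
\[
\|U^{(n)}\|_E\lesssim1,\qquad\|U^{(n)}\|_\cM\lesssim R^{nC_1}A^{-c_0}\le A^{-c_0/2}.
\]
Another application of \eqref{energy} and \eqref{bilin} shows that
\[
\|U^{(n+1)}-U^{(n)}\|_E\lesssim A^{-c_0/2}\|U^{(n)}-U^{(n-1)}\|_E\lesssim A^{-nc_0/2}.
\]
For $n=n_0$ the right side is $A^{-1}$. So $U^a=U^{(n_0)}$ satisfies the hypotheses of Proposition~\ref{criterion}, and there is a unique global strong solution $U$.

The same bounds give $\|U-V\|_E\lesssim A^{-c_0/2}$ on $(0,\infty)$. With Proposition~\ref{linear}, this yields $\int_0^\infty\|U\|^2\,dt\lesssim A^{-c_0}$. The energy $\|U(t)\|^2$ is nonincreasing, and \eqref{decay} follows. \qed

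\section{Discussion and generalization}\label{disc}

We have not proved the theorem for all data in $H^1$, nor for all smooth containers. Each hypothesis has a specific role.

The vanishing of the data at the wall gives the rapid decay \eqref{source}. This lets us discard all frequencies $|\omega|\gg A^{\varepsilon}$ and lose powers of $\omega$ freely. Data that satisfy only the no-slip condition have a slowly decaying frequency tail. For them, the dependence of Lemmas~\ref{rimreg} and~\ref{long} on $\omega$ and $h$ would have to be made nearly sharp.

The condition $b_0=\partial_3\xi_0$ is what makes \eqref{band} valid near $\omega=0$. A general $b_0$ also excites currents that circulate along the level sets of the chord length, the characteristic surfaces of \cite{Ku}. These currents feel no restoring force and decay on the resistive time scale, so \eqref{decay} cannot be expected for them. To include them in the regularity theorem, one would need to show quantitatively that they do not concentrate near the longest chord.

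The shape \eqref{shape} provides the smooth field \eqref{rimfield}, which moves short chords rigidly along the wall. This field need not generate an isometry. In Lemma~\ref{rimreg}, the absence of resonances on short chords does the work that a symmetry would otherwise do. For a general smooth container the outline of the shadow can have cusps, and a substitute for this field would be needed.

Finally, the insulating exterior enters through \eqref{wb}, which has no boundary condition on the test function. Our argument does not give this estimate for a perfectly conducting wall.

\section{Appendix: Some auxiliary facts}

\begin{lem}
A smooth bounded convex domain whose boundary has positive Gauss curvature has the form \eqref{shape}.
\end{lem}

\begin{proof}
Over the interior of the shadow of $D$, let $\zeta$ be the height of the midpoint of the chord and $\Lambda$ the square of its half length. These are smooth by the implicit function theorem. At a point of the rim, a defining function $p$ of $D$ satisfies $\partial_3p=0$, $\partial_3^2p\ne0$ and $\nabla_yp\ne0$. By the Malgrange preparation theorem, near that point $p$ is a nonvanishing multiple of $(z-\tilde\zeta(y))^2-\tilde\Lambda(y)$, with $\tilde\zeta,\tilde\Lambda$ smooth and $\nabla\tilde\Lambda\ne0$. These functions agree with $\zeta,\Lambda$ over the shadow. A partition of unity gives smooth extensions to $\R^2$ with $\Lambda<0$ outside the closed shadow.
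\end{proof}

\begin{lem}\label{potential}
Let $v\in H^4(D)$ be divergence free and tangent to $\partial D$. Then $v=\curl\Phi$ for some $\Phi\in H^1_0(D)$ with $\|\Phi\|_{H^3}\lesssim\|v\|_{H^4}$.
\end{lem}

\begin{proof}
The boundary is connected, so $v$ has a vector potential $\Phi_0$ with $\|\Phi_0\|_{H^4}\lesssim\|v\|_{H^4}$. Since $v\cdot n=0$, the tangential part of $\Phi_0$ is a closed $1$-form on the sphere $\partial D$. Hence it is the gradient of a function on $\partial D$. By the inverse trace theorem, this function extends to some $p\in H^4(D)$ with $\partial_np=\Phi_0\cdot n$. Take $\Phi=\Phi_0-\nabla p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{balls}]
Let $\|\varphi\|_E\le1$. Use a spatial Littlewood--Paley decomposition $\varphi=\sum_r\varphi_r+\varphi_*$, where $r$ runs over the dyadic numbers in $[A^{-2},1]$. The piece $\varphi_r$ has spatial frequencies $O(1/r)$, and
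\[
\sup_t\|\varphi_r\|\lesssim1,\qquad\|\varphi_r\|_{L^2_{t,x}}\lesssim r,\qquad\|\varphi_*\|_{L^2_tL^3_x}\lesssim A^{-1}.
\]
We have $\varphi_r=k_r*\varphi_r$, where $k_r=r^{-3}k(\cdot/r)$ for a fixed Schwartz function $k$. So $|\varphi_r|^2\lesssim|k_r|*|\varphi_r|^2$, and
\[
\|\varphi_rU\|^2_{L^2(\R\times D)}\lesssim\int\mu_r(t)\|\varphi_r(t)\|^2\,dt\lesssim\alpha^2 .
\]
There are $O(\log A)$ such terms. By the H\"older, Sobolev and Bernstein inequalities,
\[
\|\varphi_*U\|_{L^2_{t,x}}\lesssim A^{-1}\|U\|_{L^\infty_tH^1}\lesssim A^{-1}(AR)^{1/2}\|U\|_E .\qedhere
\]
\end{proof}

\end{document}
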